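# Endpoint bilinear estimates for rough Hamiltonian flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schippa and Tataru proved bilinear estimates for transversal rough Hamiltonian flows at the critical exponent $(d+3)/(d+1)$, with a loss $R^\varepsilon$. We remove the loss. In fact we prove a stronger asymmetric inequality for $\int |u_1|^2|u_2|^{4/(d+1)}$, which needs curvature for only one of the flows. We deduce the optimal bilinear estimate for wave equations with $C^{1,s}$ coefficients, and the endpoint estimate for general curved hypersurfaces and Hörmander-type operators. The proof is a $TT^*$ argument without induction on scales.

## 1. Introduction

Throughout, $d\ge2$, $z=(t,x)\in\mathbb R^{1+d}$, $D=-i\partial$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and
$$q=\frac{d+3}{d+1}.$$

### Previous results

The estimate $\|u_1u_2\|_{L^p}\lesssim\|u_1(0)\|_2\|u_2(0)\|_2$ for transversal free waves of unit frequency fails for $p<q$. For $p>q$ it was proved by Wolff [W] for the cone and by Tao [T2] for the paraboloid. It was extended to other surfaces in [V, SL1, B, C]. S. Lee [SL2] treated smooth variable phases, with an $\varepsilon$-loss.

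The loss-free estimate at $p=q$ is known for:

- the cone (Tao [T1]);
- smooth variable phases of cone type (J. Lee [JL1]);
- the exact elliptic paraboloid (J. Lee [JL2], Yang [Y]).

The endpoint for Carleson–Sjölin phases is left open in [JL2]. It is also left open in [Y], together with the hyperbolic and Klein–Gordon cases.

For rough coefficients, Tataru [Ta] proved null form estimates for wave operators. Schippa and Tataru [ST, Theorems 2.14 and 2.17] treated general rough flows with transversality $\nu$ on cubes of size $R$. They obtained the $L^q$ bound with constant $C_\varepsilon R^\varepsilon\nu^{-2/(d+3)}$. For wave equations with $C^{1,s}$ coefficients at frequency $N$, their constant is $C_\varepsilon N^{\frac4{3+s}\frac{d-1}{d+3}+\varepsilon}$ [ST, Theorem 1.1]. I know of no earlier loss-free estimate at $p=q$ for rough coefficients.

### New results

Let $R\ge1$, and let $J$ be a compact interval with $|J|\le R$. Call a real symbol $p(t,x,\xi)$ on $J\times\mathbb R^{2d}$ *admissible at scale $R$* if it is bounded, continuous, smooth in $(x,\xi)$, and
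$$
\begin{aligned}
|\partial_x^\alpha\partial_\xi^\beta p|&\le A_{\alpha\beta}R^{-\min(|\alpha|,\,1+|\alpha|/2)}&&(|\alpha|+|\beta|\ge1),\\
|\partial_t\partial_\xi^\beta p|&\le AR^{-1}&&(|\beta|=1,2).
\end{aligned}\tag{H}
$$
This class contains that of [ST, Assumption 4.1], which arises from $C^{1,1}$ coefficients, and it requires only Lipschitz regularity in time. Implicit constants may depend on $d$, on $A\ge4$ and on finitely many $A_{\alpha\beta}$. They do not depend on $R$ or $\sup|p|$.

With $p^w$ the Weyl quantization, put
$$\|u\|_{X_p}=\|u\|_{L^\infty(J;L^2)}+\|(D_t+p^w)u\|_{L^1(J;L^2)}.$$
For an exact solution this equals the $L^2$ norm of the data. By (2.1) below, smooth frequency cutoffs are bounded on $X_p$. We say that $u$ has *spectrum in $K$* if $\hat u(t,\cdot)$ is supported in $K$ for every $t$.

For two symbols, define at $(z,\xi,\eta)$
$$\Delta=\partial_\xi p_1(z,\xi)-\partial_\xi p_2(z,\eta),\qquad
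\mathcal D_j=\det\begin{pmatrix}H_j&\Delta\\ \Delta^T&0\end{pmatrix},$$
where $H_1=\partial_\xi^2p_1(z,\xi)$ and $H_2=\partial_\xi^2p_2(z,\eta)$. Thus $\mathcal D_j\neq0$ means that $\Delta\ne0$ and that the form $H_j$ is nondegenerate on $\Delta^\perp$.

**Theorem 1.** *Let $p_1,p_2$ be admissible at scale $R$, and let $\Omega\subset J\times\mathbb R^d$ be measurable. Let $u_j$ have spectrum in a compact set $K_j\subset B(0,A)$.*

*(i) If $|\mathcal D_1|\ge1/A$ on $\Omega\times K_1\times K_2$, then*
$$\int_\Omega|u_1|^2|u_2|^{\frac4{d+1}}\,dz\lesssim\|u_1\|_{X_{p_1}}^2\|u_2\|_{X_{p_2}}^{\frac4{d+1}}.$$

*(ii) If also $|\mathcal D_2|\ge1/A$ there, then*
$$\|u_1u_2\|_{L^q(\Omega)}\lesssim\|u_1\|_{X_{p_1}}\|u_2\|_{X_{p_2}}.$$

**Theorem 2 (small transversality).** *Let $R^{-1/2}\le\nu\le1$ and $\Omega\subset J\times B(0,R)$. Let $p_1,p_2$ be admissible, with*
$$|\partial_z\partial_\xi^\beta p_j|\le A\nu/R\qquad(|\beta|\le2).\tag{F}$$
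*Suppose that $|\Delta|\le A\nu$ and $|\mathcal D_1|,|\mathcal D_2|\ge\nu^2/A$ on $\Omega\times K_1\times K_2$. Suppose also that $K_j\subset\Gamma_j$, where either*

*(a) $\Gamma_j$ is a ball of radius $A\nu$, for $j=1,2$; or*

*(b) $\Gamma_1=\Gamma_2=\{(\xi_1,\xi'):\frac12\le\xi_1\le2,\ |\xi'|\le A\nu\}$, and both symbols are homogeneous of degree one on the $1/A$-neighbourhood of this set.*

*Then, for $u_j$ with spectrum in $K_j$, uniformly in $R$ and $\nu$,*
$$\|u_1u_2\|_{L^q(\Omega)}\lesssim\nu^{-\frac2{d+3}}\|u_1\|_{X_{p_1}}\|u_2\|_{X_{p_2}}.$$

Condition (F) is part of [ST, Assumption 2.1]. If $H_j$ is invertible, then $\mathcal D_j=-\det H_j\,\langle\Delta,H_j^{-1}\Delta\rangle$. If $\ker H_j$ is spanned by a unit vector $\omega$, then $-\mathcal D_j$ is $(\Delta\cdot\omega)^2$ times the product of the nonzero eigenvalues. So our determinant condition combines the two transversality conditions of [ST].

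**Theorem 3 (rough wave equations).** *Let $0\le s\le1$, and let $\epsilon_*>0$ be a small dimensional constant. Let $\nu_1,\nu_2\in[\frac12,2]$ with $|\nu_1-\nu_2|\ge\frac14$. For $k=1,2$ let $g_k(t,x)$ be real symmetric matrices with*
$$|g_k^{ij}-\nu_k\delta^{ij}|\le\epsilon_*,\qquad \|\nabla_{t,x}g_k\|_\infty+\sup_t\|\nabla_xg_k(t)\|_{C^{0,s}}\le A.$$
*Let $N\ge1$ and $|\xi_*|=1$. Suppose that $\partial_t^2u_k=\partial_ig_k^{ij}\partial_ju_k+f_k$, and that $u_k$ has spectrum in $\{N/2\le|\xi|\le2N,\ |\xi/|\xi|-\xi_*|\le\epsilon_*\}$. Then*
$$N^2\|u_1u_2\|_{L^q([0,1]\times\mathbb R^d)}\lesssim N^{\frac4{3+s}\frac{d-1}{d+3}}\prod_{k=1}^2\big(\|\nabla_{t,x}u_k(0)\|_2+\|f_k\|_{L^1L^2}\big).$$
*For every $s$, the dependence on $N$ is optimal in this class of metrics, up to a constant factor.*

This is [ST, Theorem 1.1] with $\varepsilon=0$, with less time regularity, and with $\|f_k\|$ in place of $N\|f_k\|$.

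**Corollary 4 (smooth phases).** *Let $\phi_j$ be smooth and real, let $b_j\in C_c^\infty(\mathbb R^{1+d}\times\mathbb R^d)$, and set*
$$T_j^Rf(z)=\int e^{iR\phi_j(z/R,\omega)}b_j(z/R,\omega)f(\omega)\,d\omega.$$
*Assume that $\partial_z\partial_\omega\phi_j$ has rank $d$ on $\operatorname{supp}b_j$. Whenever $(z,\omega_j)\in\operatorname{supp}b_j$ for $j=1,2$, assume that the hypersurfaces $\omega\mapsto\partial_z\phi_j(z,\omega)$ have distinct tangent spaces $\Pi_j$ at $\omega_j$, and that both second fundamental forms are nondegenerate on $\Pi_1\cap\Pi_2$. Then, uniformly in $R\geq1$,*
$$\|T_1^Rf_1\,T_2^Rf_2\|_{L^q(\mathbb R^{1+d})}\lesssim\|f_1\|_2\|f_2\|_2.$$

Taking phases linear in $z$ and letting $R\to\infty$ gives the global endpoint extension estimate for such pairs of surfaces. Two transversal caps of the sphere are an example.

**Scope.** Theorems 2.14 and 2.17 of [ST] are stated under wave packet axioms which themselves allow losses $R^\delta$. We work instead with the symbols for which [ST] verify those axioms. In Theorem 2(b) the two sectors have a common axis. For different axes, Theorem 1 removes the loss for each fixed $\nu$, but we do not track the dependence on $\nu$. We do not treat the small-angle self-interaction theorems of [ST, §5.3].

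**Method.** We regard $w=|u_2|$ as a weight for the first flow. The new ingredient is Proposition 7: the part of $TT^*$ with time separation $r$, multiplied on both sides by $w$, has norm $O(r^{-(d-1)/2})$ on $L^2$. The scales are then summed in the manner of Keel and Tao [KT]. The geometric input is the transversality between a tube and a cone of resonant tubes. This idea comes from [W, T2] and is used for curved tubes in [SL2, ST]. Weighting one wave by the other was suggested by the wave tables of [T1].

## 2. Two standard tools

Let $|a|_*$ be the $C^{M_0}$ norm of $a$ in $(x,\xi)$, where $M_0=M_0(d)$ is large. The Calderón–Vaillancourt theorem and the first-order remainder formulas of the Weyl calculus (see [Z, Chapter 4]) give the following bounds for $L^2$ operator norms:
$$
\begin{gathered}
\|a^w\|\lesssim|a|_*,\qquad\|a^w-a(x,D)\|\lesssim|\partial_xa|_*,\\
\|a^wb^w-(ab)^w\|\lesssim|\partial_xa|_*|\partial_\xi b|_*+|\partial_\xi a|_*|\partial_xb|_*.
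\end{gathered}\tag{2.1}
$$

Extend an admissible $p$ to all times by keeping it constant in $t$ beyond each end of $J$. The propagator $S(t,t')$ of $D_t+p^w$ is unitary and preserves the Schwartz class $\mathcal S$.

Fix a time $t_0$, a scale $1\le\rho\le R^{1/2}$, and $g\in\mathcal S$ with $\|g\|_2=(2\pi)^{-d/2}$. For $T=(y,\eta)\in\mathbb R^{2d}$ put
$$g_T(x)=\rho^{-d/2}e^{i\eta\cdot(x-y)}g\big((x-y)/\rho\big).$$
By Plancherel's theorem,
$$f=\int\langle f,g_T\rangle g_T\,dT,\qquad\int|\langle f,g_T\rangle|^2dT=\|f\|_2^2.\tag{2.2}$$
Let $(x_T(t),\xi_T(t))$ be the bicharacteristic of $p$ equal to $T$ at time $t_0$. By (H),
$$|\dot x_T|\lesssim1,\qquad|\dot\xi_T|\lesssim R^{-1}.\tag{2.3}$$
Define $\psi_T$ by $\psi_T(t_0)=0$ and $\dot\psi_T=\xi_T\cdot\dot x_T-p(t,x_T,\xi_T)$. The following is the wave packet construction of Koch and Tataru [KoT]; see also [ST, §4].

**Lemma 5.** *For $|t-t_0|\le6\rho^2$,*
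$$S(t,t_0)g_T(x)=\rho^{-d/2}e^{i\psi_T(t)+i\xi_T(t)\cdot(x-x_T(t))}\,G_T\Big(t,\frac{x-x_T(t)}\rho\Big),$$
*where $G_T(t,\cdot)$ and $\rho^2\partial_tG_T(t,\cdot)$ are uniformly bounded in $\mathcal S$.*

*Proof.* Substitution gives $G_T(t_0)=g$ and $\rho^2D_tG_T+\ell^wG_T=0$. Here $\ell(t,y,\eta)$ is $\rho^2p(t,x_T+\rho y,\xi_T+\eta/\rho)$ minus its first-order Taylor polynomial at $(y,\eta)=0$. By (H) and $\rho^2\le R$, all derivatives of $\ell$ in $(y,\eta)$ of order at least two are uniformly bounded.

Let $Z$ be a product of $k$ of the operators $y_i$ and $D_{y_i}$. Then $[\ell^w,Z]$ is a linear combination of terms $(\partial^\gamma\ell)^wZ'$, where $|\gamma|\ge1$ and $Z'$ is such a product of length $k-|\gamma|$. If $|\gamma|\ge2$, then $(\partial^\gamma\ell)^w$ is bounded. If $|\gamma|=1$, then $\partial^\gamma\ell$ vanishes at the origin, so Taylor's formula and (2.1) give
$$\|(\partial^\gamma\ell)^wh\|_2\lesssim\|h\|_2+\|yh\|_2+\|Dh\|_2.$$
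Since $\ell^w$ is symmetric, the energy $E_k=\sum_{\operatorname{length}Z\le k}\|ZG_T\|_2^2$ satisfies $|\dot E_k|\lesssim\rho^{-2}E_k$. Gronwall's inequality bounds $G_T$ in $\mathcal S$. The equation then bounds $\rho^2\partial_tG_T$. ∎

## 3. A summation lemma

Let $\mathcal U(t)$, $t\in J$, be a strongly continuous family of operators on $L^2(\mathbb R^d)$ with norms $O(1)$. For an interval $I\subset J$, define $\mathcal U_I:L^2_x\to L^2_{t,x}$ by $\mathcal U_If=\mathbf 1_I(t)\,\mathcal U(t)f$. Call $I,I'$ an *$r$-pair* if $|I|=|I'|=r$ and $r\le\operatorname{dist}(I,I')\le2r$.

**Lemma 6.** *Let $n>0$, and let $w\ge0$ be bounded and measurable on $J\times\mathbb R^d$. Suppose that $\|w\,\mathcal U_I\mathcal U_{I'}^*\,w\|\lesssim r^{-n}$ for all $r>0$ and all $r$-pairs in $J$. Then $\|w^{1/(n+1)}\mathcal U_J\|\lesssim1$.*

*Proof.* The dyadic Whitney decomposition of $J\times J$ off the diagonal gives $\mathcal U_J\mathcal U_J^*=\sum_rP_r$, with $r\in2^{-\mathbb N}|J|$. Here $P_r$ is a sum of operators $\mathcal U_I\mathcal U_{I'}^*$ over dyadic $r$-pairs, and each interval has at most three partners. So for any sets $E,E'$, the norm of $\mathbf 1_EP_r\mathbf 1_{E'}$ is at most three times the largest norm of a summand.

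For $k\in\mathbb Z$, let $e_k$ be the indicator function of $\{2^{-k-1}<w^{2/(n+1)}\le2^{-k}\}$. The hypothesis gives
$$\|e_kP_re_l\|\lesssim2^{(k+l)(n+1)/2}r^{-n}.\tag{3.1}$$
Also $\|\mathcal U_I\|\lesssim r^{1/2}$, so $\|P_r\|\lesssim r$. Hence
$$\|e_k\mathcal U_J\|^2\lesssim\sum_r\min\big(r,\,2^{k(n+1)}r^{-n}\big)\lesssim2^k.$$
Using this on one side of each summand of $P_r$ gives
$$\|e_kP_re_l\|\lesssim2^{k/2}r^{1/2}.\tag{3.2}$$

Let $k\le l$. Use (3.2) for $r\le2^{(k+3l)/4}$ and (3.1) for larger $r$. Then
$$
2^{-(k+l)/2}\|e_k\,\mathcal U_J\mathcal U_J^*e_l\|
\lesssim\sum_r\min\Big\{\Big(\frac r{2^l}\Big)^{1/2},\Big(\frac{2^{(k+l)/2}}r\Big)^n\Big\}
\lesssim2^{-(l-k)/8}+2^{-n(l-k)/4}.
$$
The case $k>l$ follows by taking adjoints. The $e_k$ are mutually orthogonal projections, and $w^{1/(n+1)}e_k\le2^{-k/2}$. Schur's test therefore bounds $w^{1/(n+1)}\mathcal U_J\mathcal U_J^*w^{1/(n+1)}$. ∎

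## 4. The bilinear dispersive estimate

Let $p_1,p_2$ be admissible, with propagators $S_1,S_2$. Fix $\xi^1,\xi^2\in B(0,A)$ such that
$$|\mathcal D_1(z,\xi^1,\xi^2)|\ge1/A\qquad(z\in\Omega).\tag{4.1}$$
Let $\delta>0$ be a small constant, to be fixed in Step 5. It depends only on $d$ and the constants in (H) and (4.1). Let $B_j=B(\xi^j,\delta)$, and let $\chi_j\in C_c^\infty(B_j)$ be real with $\partial^\beta\chi_j=O_{\beta,\delta}(1)$. Constants may depend on $\delta$, except those in the notation $O(\delta)$.

**Proposition 7.** *Suppose that $|J|\le\delta R$ and $\|u_2\|_{X_{p_2}}\le1$. Put*
$$\mathcal U(t)=\chi_1(D)S_1(t,\min J),\qquad w=\mathbf 1_\Omega|\chi_2(D)u_2|.$$
*Then every $r$-pair $I,I'\subset J$ satisfies*
$$\|w\,\mathcal U_I\mathcal U_{I'}^*\,w\|\lesssim r^{-(d-1)/2}.$$

*Proof.* Bernstein's inequality gives $w\lesssim1$, so the norm is $O(r)$. We may therefore assume $r\ge1$. Put $\rho=r^{1/2}$, fix $t_0\in I$, and set
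$$\Phi^j_T(t)=\chi_j(D)S_j(t,t_0)g_T.$$
Outside Step 2, $T$ labels packets and bicharacteristics of $p_1$, while $U,U'$ label those of $p_2$. Write $\Omega_I=\Omega\cap(I\times\mathbb R^d)$.

**Step 1: reduction to free waves.** By (2.2), $\mathcal U(t)\mathcal U(t')^*=\int\Phi^1_T(t)\otimes\overline{\Phi^1_T(t')}\,dT$. So it suffices to prove
$$\Lambda:=\int\Big|\int Fv\,\Phi_T^1\,dz\Big|\,\Big|\int F'v'\,\Phi_T^1\,dz\Big|\,dT\lesssim\rho^{-(d-1)}\|F\|_2\|F'\|_2\tag{4.2}$$
for $v=v'=\chi_2(D)u_2$, with $F$ vanishing off $\Omega_I$ and $F'$ vanishing off $\Omega_{I'}$.

By Duhamel's formula, $u_2$ is a superposition, of total mass at most one, of $L^2$-normalized exact solutions multiplied by indicator functions of time intervals. The indicators can be absorbed into $F$ and $F'$. It is therefore enough to prove (4.2) for
$$v=\int c(U)\Phi_U^2\,dU,\qquad v'=\int c'(U')\Phi^2_{U'}\,dU',\qquad\|c\|_2=\|c'\|_2=1.$$

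**Step 2: a packet on a cube.** Tile $\mathbb R^{1+d}$ by cubes of side $\rho$. Let $Q$ range over the cubes meeting $\Omega_I$, and choose $z_Q=(t_Q,x_Q)\in Q\cap\Omega_I$. Define $Q'$ and $z_{Q'}$ in the same way from $\Omega_{I'}$. Put $M=4d+2$ and $d_j(\xi)=\operatorname{dist}(\xi,B_j)$. For a packet $T$ of $p_j$, set
$$W_Q^j(T)=\Big\langle\frac{x_T(t_Q)-x_Q}\rho\Big\rangle^{-M}\big\langle\rho\,d_j(\xi_T(t_Q))\big\rangle^{-M}.$$
Also set
$$\gamma^j_Q(t)=\int_{t_Q}^t\big(p_j(s,x_Q,0)-p_j(z_Q,0)\big)\,ds,$$
which does not depend on $T$. Write $\xi=\xi_T(t_Q)$. We claim that on the doubled cube $2Q$,
$$\Phi_T^j=\rho^{-d/2}e^{-i\gamma_Q^j(t)}e^{i(\xi\cdot x-p_j(z_Q,\xi)t)}\,b^j_{Q,T},\tag{4.3}$$
where
$$|(\rho\partial_t)^k(\rho\partial_x)^\alpha b^j_{Q,T}|\lesssim W_Q^j(T)\qquad(k\le1,\ |\alpha|\le d).\tag{4.4}$$

To see this, drop the index $j$. Lemma 5 gives $b_{Q,T}=e^{i\vartheta}\tilde G\big(t,(x-x_T(t))/\rho\big)$, where
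$$\tilde G=\chi(\xi_T(t)+D/\rho)G_T,\qquad
\vartheta=\psi_T+\xi_T\cdot(x-x_T)+\gamma_Q+p(z_Q,\xi)t-\xi\cdot x.$$
On $2Q$, (2.3) gives $|x_T(t)-x_T(t_Q)|\lesssim\rho$ and $|\xi_T(t)-\xi|\lesssim\rho/R\le1/\rho$.

The Fourier transform of $\tilde G(t)$ vanishes on the ball of radius $\rho\,d_j(\xi_T(t))$ about the origin. So Lemma 5 and (2.3) bound every Schwartz seminorm of $\tilde G$ and of $\rho^2\partial_t\tilde G$ by any negative power of $\langle\rho\,d_j(\xi)\rangle$.

The phase $\vartheta$ is affine in $x$, with $\partial_x\vartheta=O(\rho^{-1})$ and $\partial_t\partial_x\vartheta=O(\rho^{-2})$. Moreover,
$$
\begin{aligned}
\partial_t\vartheta={}&\dot\xi_T\cdot(x-x_T)-\big[p(t,x_T,\xi_T)-p(t,x_Q,\xi)\big]\\
&-\big[p(t,x_Q,\xi)-p(t,x_Q,0)-p(z_Q,\xi)+p(z_Q,0)\big].
\end{aligned}
$$
The last bracket is $O(|\xi|\rho/R)$ by the bound on $\partial_t\partial_\xi p$. Hence
$$\rho|\partial_t\vartheta|\lesssim\big\langle(x_T(t_Q)-x_Q)/\rho\big\rangle+|\xi|.$$
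The rapid decay of $\tilde G$ absorbs this factor. This proves (4.4).

**Step 3: testing a product of packets.** Define
$$\zeta_Q(\xi,\eta)=\big(-p_1(z_Q,\xi)-p_2(z_Q,\eta),\ \xi+\eta\big)\in\mathbb R^{1+d},$$
and abbreviate $\zeta_Q(T,U)=\zeta_Q(\xi_T(t_Q),\xi_U(t_Q))$. Put
$$m(\tau,\xi)=\langle\tau\rangle^{-2}\langle\xi\rangle^{-2d},\qquad F_Q=\mathbf 1_QFe^{-i\gamma_Q^1-i\gamma_Q^2}.$$
Let $b$ be the product of $b^1_{Q,T}b^2_{Q,U}$ and a bump function adapted to $2Q$ and equal to one on $Q$. By (4.4),
$$\int|\hat b(\zeta)|^2\,m(\rho\zeta)^{-1}\,d\zeta\lesssim\rho^{d+1}W_Q^1(T)^2\,W_Q^2(U)^2.$$
By (4.3), $\int_QF\Phi_T^1\Phi_U^2\,dz=\rho^{-d}\int F_Q\,e^{i\zeta_Q(T,U)\cdot z}\,b\,dz$. Plancherel's theorem and Cauchy–Schwarz give
$$\Big|\int_QF\,\Phi_T^1\Phi_U^2\,dz\Big|\lesssim\rho^{-(d-1)/2}\,W^1_Q(T)W^2_Q(U)\,\mathcal F_Q(T,U),$$
where
$$\mathcal F_Q(T,U)^2=\int m\big(\rho(\zeta-\zeta_Q(T,U))\big)\,|\widehat{F_Q}(-\zeta)|^2\,d\zeta.$$

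Define $\mathcal F'_{Q'}$ from $F'$ in the same way, and write $\mathcal W=W_Q^1(T)W_Q^2(U)W^1_{Q'}(T)W^2_{Q'}(U')$. Then
$$\Lambda\lesssim\rho^{-(d-1)}\sum_{Q,Q'}\iiint\mathcal W\cdot|c'(U')|\mathcal F_Q(T,U)\cdot|c(U)|\mathcal F'_{Q'}(T,U')\,dT\,dU\,dU'.$$
We apply Cauchy–Schwarz with the factors grouped as displayed. The key point is that $F$ is paired with the wave $v'$ from the other time interval. By symmetry, it remains to show that
$$\sum_{Q,Q'}\iiint\mathcal W\,|c'(U')|^2\mathcal F_Q(T,U)^2\,dT\,dU\,dU'\lesssim\|F\|_2^2.$$
Since $\|c'\|_2=1$ and $\sum_Q\|F_Q\|_2^2=\|F\|_2^2$, it is enough to prove, uniformly in $Q$, $\zeta$ and $U'$, that
$$\Sigma:=\sum_{Q'}\iint\mathcal W\;m\big(\rho(\zeta-\zeta_Q(T,U))\big)\,dT\,dU\lesssim1.\tag{4.5}$$

**Step 4: removing the tails.** Hamiltonian flows preserve Lebesgue measure. We may thus parametrize $T$ and $U$ by their phase space positions $(x,\xi)$ and $(y,\eta)$ at time $t_Q$. Put
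$$Y=Y(s,x,\xi)=x_T(s)-x_{U'}(s).$$

By (2.3), the weights $W^j_{Q'}$ change by a bounded factor when $t_{Q'}$ is replaced by any $s\in I'$ with $|s-t_{Q'}|\le\rho$. The set of such $s$ has measure at least $\rho$. Averaging in $s$ and summing over the cubes gives
$$\sum_{Q'}W^1_{Q'}(T)W^2_{Q'}(U')\lesssim\rho^{-1}\int_{I'}\langle Y/\rho\rangle^{-M}\langle\rho\,d_2(\xi_{U'}(s))\rangle^{-M}ds.$$
Integration in $y$ contributes $\rho^d$. Therefore
$$\Sigma\lesssim\rho^{d-1}\int_{I'}\iiint\frac{m\big(\rho(\zeta-\zeta_Q(\xi,\eta))\big)\,dx\,d\xi\,d\eta\,ds}{\big[\langle\frac{x-x_Q}\rho\rangle\,\langle\frac Y\rho\rangle\,\langle\rho d_1(\xi)\rangle\,\langle\rho d_2(\eta)\rangle\,\langle\rho d_2(\xi_{U'}(s))\rangle\big]^M}.\tag{4.6}$$

Call $(x,\xi,\eta,s)$ *good* if
$$|x-x_Q|\le r,\quad|Y|\le r,\quad d_1(\xi)\le\delta,\quad d_2(\eta)\le\delta,\quad d_2(\xi_{U'}(s))\le\delta.$$
At any other point, one of the five brackets in (4.6) is at least $\delta\rho$. Half of the exponent $M$ then gives a factor $O(\rho^{-M/2})$. The other half makes the integral in $(x,\xi,\eta)$ of size $O(\rho^d)$. So the points that are not good contribute
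$$O(\rho^{d-1}\cdot r\cdot\rho^d\cdot\rho^{-M/2})=O(1).$$

**Step 5: the geometry.** Fix $x$ and omit it from $Y$. We claim that any two good points with this $x$ satisfy
$$|\xi-\tilde\xi|+|\eta-\tilde\eta|+\frac{|s-\tilde s|}r\lesssim|\zeta_Q(\xi,\eta)-\zeta_Q(\tilde\xi,\tilde\eta)|+\frac{|Y(s,\xi)-Y(\tilde s,\tilde\xi)|}r.\tag{4.7}$$

Put $v_j=\partial_\xi p_j(z_Q,\xi^j)$, $\Delta=v_1-v_2$ and $H=\partial_\xi^2p_1(z_Q,\xi^1)$. Consider the bicharacteristic $U'$, and all bicharacteristics $T$ starting at time $t_Q$ from $\{x\}\times\overline{B(\xi^1,2\delta)}$. A good point exists and $r\le|J|\le\delta R$. So, throughout $J$, their positions are within $O(\delta R)$ of $x_Q$. Their frequencies are within $O(\delta)$ of $\xi^2$ and $\xi^1$ respectively. By (H),
$$\dot x_T=v_1+O(\delta),\qquad\dot x_{U'}=v_2+O(\delta),\qquad\partial_\xi^2p_1(t,x_T,\xi_T)=H+O(\delta).$$

The matrices $X=\partial_\xi x_T$ and $\Xi=\partial_\xi\xi_T$ satisfy $X(t_Q)=0$, $\Xi(t_Q)=\mathrm{Id}$, and
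$$\dot X=O(R^{-1})X+(H+O(\delta))\,\Xi,\qquad\dot\Xi=O(R^{-2})X+O(R^{-1})\,\Xi.$$
Gronwall's inequality bounds $|X|/R+|\Xi|$. The equations then give $\Xi=\mathrm{Id}+O(\delta)$, and $X(s)=(s-t_Q)(H+O(\delta))$.

Set $a=\xi-\tilde\xi$, $a'=\eta-\tilde\eta$ and $\sigma=(s-\tilde s)/(s-t_Q)$. Note that $r\le|s-t_Q|\le4r$. Integrate the derivative bounds above, first along segments in frequency and then in time. We find that
$$\Big(\zeta_Q(\xi,\eta)-\zeta_Q(\tilde\xi,\tilde\eta),\ \frac{Y(s,\xi)-Y(\tilde s,\tilde\xi)}{s-t_Q}\Big)$$
equals
$$\big(-v_1\cdot a-v_2\cdot a',\ \ a+a',\ \ Ha+\sigma\Delta\big)+O(\delta)\big(|a|+|a'|+|\sigma|\big).$$
The main term is a linear map of $(a,a',\sigma)\in\mathbb R^{2d+1}$ with bounded entries. Adding $v_2\cdot(a+a')$ to its first component turns that component into $-\Delta\cdot a$. Its determinant is therefore $\pm\mathcal D_1(z_Q,\xi^1,\xi^2)$. By (4.1), its inverse is bounded independently of $\delta$. We fix $\delta$ small enough to absorb the error, and (4.7) follows.

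**Step 6: conclusion.** Multiply (4.7) by $\rho$. It shows that, on the good points with fixed $x$, the map
$$(\rho\xi,\rho\eta,s/\rho)\longmapsto(\rho\zeta_Q,\,Y/\rho)$$
pulls back each unit cube of $\mathbb R^{2d+1}$ to a set of diameter $O(1)$. That set has $d\xi\,d\eta\,ds$-measure $O(\rho^{1-2d})$.

The suprema over unit lattice cubes of the function $(\zeta',y')\mapsto m(\rho\zeta-\zeta')\langle y'\rangle^{-M}$ have a bounded sum. Integration in $x$ gives a factor $\rho^d$. So the good points contribute $O(\rho^{d-1}\rho^{1-2d}\rho^d)=O(1)$ to (4.6). This proves (4.5). ∎

### Proof of Theorem 1

Normalize $\|u_2\|_{X_{p_2}}=1$. Split $J$ into $O(1)$ intervals $J'$ of length at most $\delta R$. Use a smooth partition of unity on $K_j$ to write $u_j$ as a sum of $O(1)$ pieces $\chi_j(D)u_j$, with each $\chi_j$ supported in a $\delta$-ball centred in $K_j$.

For each choice of pieces, apply Proposition 7 and then Lemma 6 with $n=(d-1)/2$. This gives
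$$\Big\|\,|\chi_2(D)u_2|^{\frac2{d+1}}\,\chi_1(D)S_1(t,\min J')f\,\Big\|_{L^2(\Omega_{J'})}\lesssim\|f\|_2.$$
By Duhamel's formula and Minkowski's inequality, we may replace the free solution by $u_1$ and $\|f\|_2$ by $\|u_1\|_{X_{p_1}}$. Summing the pieces proves (i).

For (ii), write
$$|u_1u_2|^q=\big(|u_1||u_2|^{\frac2{d+1}}\big)\big(|u_2||u_1|^{\frac2{d+1}}\big).$$
Apply Cauchy–Schwarz, and use (i) in both orders. ∎

## 5. Proof of Theorem 2

Normalize $\|u_j\|_{X_{p_j}}=1$. In case (a), let $\xi^j$ be the centre of $\Gamma_j$, and put $L=\nu\,\mathrm{Id}$ and $\mu=\nu^2$. In case (b), put $\xi^j=0$, $L=\operatorname{diag}(1,\sqrt\nu,\dots,\sqrt\nu)$ and $\mu=\nu$. In both cases
$$\tilde R:=\mu R\ge1,\quad\|L^{-1}\|=\mu^{-1/2},\quad\nu\|L\|=\mu,\quad(\det L)^2\mu^{-(d+1)}=\nu^{-2}.\tag{5.1}$$

**Localization.** Let $h\in C_c^\infty(B(0,3))$ equal one on $B(0,2)$. Let $\gamma\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ be the identity on $B(0,3)$. Put $u_j'=h(x/R)u_j$, and replace $p_j$ by $p_j(t,R\gamma(x/R),\xi)$. The hypotheses on the symbols persist, and (2.1) gives $\|u_j'\|_{X_{p_j}}\lesssim1$.

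By (F) and $|\Delta|\le A\nu$, there are now points $\eta^j\in K_j$ and a vector $v=O(1)$ such that
$$|\partial_\xi p_j(z,\eta^j)-v|\lesssim\nu\qquad\text{for all }z\text{ and }j=1,2.\tag{5.2}$$

**Rescaling.** Put $\tilde t=\mu t$ and $\tilde x=L(x-vt)$. Define
$$u_j'=(\det L)^{1/2}e^{i\xi^j\cdot x}\,\tilde u_j(\tilde t,\tilde x),\qquad
\tilde p_j(\tilde t,\tilde x,\tilde\xi)=\mu^{-1}\big(p_j(t,x,\xi^j+L\tilde\xi)-v\cdot L\tilde\xi\big).$$
This preserves the $X$ norms. Let $\tilde K_j\subset\tilde\Gamma_j$ be the rescaled frequency sets. Let $\Gamma_j^+$ be the $1/A$-neighbourhood of $\tilde\Gamma_j$; it is convex and uniformly bounded. We check (H) at scale $\tilde R$.

- For $|\alpha|\ge2$, the bounds hold everywhere by (5.1).
- For $|\alpha|=1$, we need $|\partial_{\tilde\xi}^\beta\partial_xp_j|\lesssim\mu^{1/2}/R$. In case (a) this follows from (F) if $\beta=0$, and from (H) otherwise. In case (b), the Landau–Kolmogorov inequality in $\xi$, applied with (F) and (H), gives $|\partial_\xi^\beta\partial_xp_j|\lesssim\nu^{1/2}/R$. So these bounds also hold everywhere.
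- For $|\beta|=1,2$, (F) gives $|\partial_{\tilde t}\partial_{\tilde\xi}^\beta\tilde p_j|\lesssim\mu^{-2}\|L\|\nu/R=1/\tilde R$.
- For $\alpha=0$, we work on $\Gamma_j^+$. In case (a), derivatives of order at least two are bounded by (H). In case (b), this is immediate for derivatives of order at least two in $\tilde\xi'$. It follows inductively for all $|\beta|\ge2$ from $\tilde\xi_1\ge\frac14$ and Euler's identity $\tilde\xi\cdot\nabla\partial^\beta\tilde p_j=(1-|\beta|)\partial^\beta\tilde p_j$. In both cases (5.2) then bounds the first derivatives.

By (5.1), the rescaled determinants equal $\nu^{-2}\mathcal D_j$. So they are bounded away from zero on $\tilde\Omega\times\tilde K_1\times\tilde K_2$. This remains true on small neighbourhoods of the $\tilde K_j$ of uniform size. Choose cutoffs $\chi_j$ supported in these neighbourhoods and equal to one on $\tilde K_j$. Choose smooth maps $\kappa_j:\mathbb R^d\to\Gamma_j^+$ with uniformly bounded derivatives, equal to the identity on $\operatorname{supp}\chi_j$.

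Then $p_j^\sharp=\tilde p_j(\tilde z,\kappa_j(\tilde\xi))$ is admissible at scale $\tilde R$. We have $\chi_j\tilde p_j=\chi_jp_j^\sharp$ and $|\partial_{\tilde x}\tilde p_j|_*\lesssim1/\tilde R$. So (2.1) gives $\|\chi_j(D)\tilde u_j\|_{X_{p_j^\sharp}}\lesssim1$.

Apply Theorem 1(ii) to the functions $\chi_j(D)\tilde u_j$. Scaling back multiplies the $L^q$ norm of their product by
$$\det L\,(\mu\det L)^{-1/q}=\nu^{-2/(d+3)}.$$
Finally, the scaled-back function differs from $u_j$ by $\chi_j(L^{-1}(D-\xi^j))(u_j-u_j')$. The kernel of this multiplier decays rapidly beyond distance $\|L^{-1}\|\le R^{1/2}$, and $u_j-u_j'$ vanishes for $|x|<2R$. So the difference is $O(R^{-10d})$ on $\Omega$. This is negligible, since $|u_j|\lesssim1$ and $|\Omega|\lesssim R^{d+1}$. ∎

## 6. Proof of Theorem 3

Assume that $\xi_*=e_1$ and that both factors on the right equal one. For bounded $N$ the estimate follows from the energy and Bernstein inequalities, so let $N$ be large. Put
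$$U_k(z)=N^{1-d/2}u_k(z/N),\qquad G_k(z)=g_k(z/N),\qquad R=N^{\frac{2(1+s)}{3+s}}\in[N^{2/3},N].$$
Then $N^2\|u_1u_2\|_q=N^{\frac{d-1}{d+3}}\|U_1U_2\|_q$, so we must prove
$$\|U_1U_2\|_{L^q([0,N]\times\mathbb R^d)}\lesssim(N/R)^{\frac{d-1}{d+3}}.\tag{6.1}$$
The $U_k$ have spectrum in a fixed narrow sector $K$ around $e_1$. Their forcing terms $F_k$ are $O(1)$ in $L^1L^2$. By the energy inequality, $U_k$ and $D_tU_k$ are $O(1)$ in $L^\infty L^2$.

**Step 1: half-waves.** Drop the index $k$. Let $G^{(\ell)}$ be the convolution of $G$ in $x$ with an even nonnegative mollifier of width $\ell$. Let $\chi\in C_c^\infty(\mathbb R^d\setminus0)$ be real and equal to one for $\frac14\le|\xi|\le4$. Let $\chi_0$ equal one on $K$ and be supported in its $\epsilon_*$-neighbourhood. Put
$$a^{(\ell)}=\chi\,(G^{(\ell)}\xi\cdot\xi)^{1/2},\qquad P=(a^{(1)})^w,\qquad B=\chi_0(D)\big(\chi\,(G^{(1)}\xi\cdot\xi)^{-1/2}\big)^w.$$

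Since $|\nabla_zG|\lesssim1/N$, (2.1) gives $\|\partial_tB\|\lesssim1/N$. It also gives the following identities on functions with spectrum in $K$, modulo operators of norm $O(1/N)$:
$$-\partial_iG^{ij}\partial_j=P^2,\qquad PB=1,\qquad BP^2=P.$$
Hence the functions $V^\pm=\frac12(U\mp BD_tU)$ satisfy $U=V^++V^-$ and
$$(D_t\pm P)V^\pm=\pm\tfrac12BF+O_{L^2}(1/N).$$

Fix a sign for each $k$. Write $V_k=V_k^\pm$, $a_k=\pm a_k^{(1)}$ and $E_k=(D_t+a_k^w)V_k$. Then $\|V_k\|_{L^\infty L^2}+\|E_k\|_{L^1L^2}\lesssim1$ on $[0,N]$. It suffices to prove (6.1) for $V_1V_2$.

**Step 2: local estimates.** Let $\ell=R^{1/2}$, so that $(\ell/N)^{1+s}=1/R$. Then
$$|G_k-G_k^{(\ell)}|\lesssim R^{-1},\qquad|\partial_x^\alpha G_k^{(\ell)}|\lesssim R^{-1-|\alpha|/2}\quad(|\alpha|\ge2).$$
So $p_k=\pm a_k^{(\ell)}$ is admissible at scale $R$, and $\|p_k^w-a_k^w\|\lesssim1/R$.

On the $2\epsilon_*$-neighbourhood of $K$, both $p_k$ and $a_k$ have $\xi$-gradient $\pm\sqrt{\nu_k}\,e_1+O(\epsilon_*)$. Their $\xi$-Hessians are $\pm\sqrt{\nu_k}\,|\xi|^{-1}\operatorname{diag}(0,1,\dots,1)+O(\epsilon_*)$. Hence $|\mathcal D_1|,|\mathcal D_2|\gtrsim1$ there, for all choices of signs.

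Let $\omega$ be the convolution on $\mathbb R$ of $\langle\cdot\rangle^{-1}$ with a nonzero nonnegative Schwartz function whose Fourier transform has compact support. Then $\omega\sim\langle\cdot\rangle^{-1}$ and $|\omega'|\lesssim\omega$. For $n\in\mathbb Z$, put $\omega_n(x)=\omega(x_1/R-n)$. Multiplication by $\omega_n$ enlarges spectra by only $O(1/R)$.

Split $[0,N]$ into intervals $I$ with $R/2\le|I|\le R$. Let $\mathcal N_k(I,n)$ be the $X_{p_k}$ norm of $\omega_nV_k$ on $I$. Theorem 1(ii) gives
$$\|V_1V_2\|_q^q\lesssim\sum_{I,n}(\mathcal N_1\mathcal N_2)^q.\tag{6.2}$$

The kernel of $a_k^w$ decays rapidly off the diagonal. So Schur's test gives $\|[a_k^w,\omega_n]\omega_n^{-1}\|\lesssim1/R$. By Gronwall's inequality, for every $t\in I$,
$$\mathcal N_k(I,n)\lesssim\|\omega_nV_k(t)\|_2+h_k(I,n),\qquad h_k(I,n):=\|\omega_nE_k\|_{L^1(I;L^2)}.\tag{6.3}$$
Since $\sum_n\omega_n^2\lesssim1$, Minkowski's inequality gives $\sum_{I,n}h_k^2\lesssim1$. Thus $\sum_n\mathcal N_k^2\lesssim1$ for each $I$, and
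$$\sum_{I,n}\mathcal N_1\mathcal N_2\lesssim N/R.\tag{6.4}$$

**Step 3: an interaction estimate.** We claim that
$$\sum_{I,n}(\mathcal N_1\mathcal N_2)^2\lesssim1.\tag{6.5}$$
Put $V(t,x,y)=V_1(t,x)V_2(t,y)$ and $\psi=\langle(x_1-y_1)/R\rangle^{-1}$. We have $\sum_n\omega_n(x)^2\omega_n(y)^2\lesssim\psi^2$. Multiply the two inequalities (6.3), square, and average over $t\in I$. This reduces (6.5) to
$$R^{-1}\int_0^N\|\psi V(t)\|_2^2\,dt\lesssim1.\tag{6.6}$$

We use an interaction functional of the type found in [PV]. Let $\Theta=\arctan((x_1-y_1)/R)$, and let
$$b=\partial_{\xi_1}a_1(t,x,\xi)-\partial_{\eta_1}a_2(t,y,\eta).$$
Let $a_1^w$ act in $x$ and $a_2^w$ in $y$. In the kernel of each commutator, expand $\Theta$ about the midpoint and apply Schur's test to the remainder. This gives
$$i[a_1^w+a_2^w,\Theta]=R^{-1}(\psi^2b)^w+O(R^{-2}).$$

After exchanging the indices if necessary, $b\ge2c>0$ on a fixed neighbourhood of the spectrum of $V$. Let $e$ be $(b-c)^{1/2}$ times a real cutoff in $(\xi,\eta)$ that is supported in this neighbourhood and equals one on the spectrum. By (2.1),
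$$\langle(\psi^2b)^wV,V\rangle=c\|\psi V\|_2^2+\|(\psi e)^wV\|_2^2+O(1/R).$$
Consequently,
$$\frac d{dt}\langle\Theta V,V\rangle\ge\frac cR\|\psi V\|_2^2-C\big(R^{-2}+\|E_1(t)\|_2+\|E_2(t)\|_2\big).$$
Since $\Theta$ is bounded and $N\le R^2$, integration in time proves (6.6).

By (6.2), (6.4), (6.5) and Hölder's inequality,
$$\|V_1V_2\|_q^q\lesssim\Big(\sum\mathcal N_1\mathcal N_2\Big)^{2-q}\Big(\sum(\mathcal N_1\mathcal N_2)^2\Big)^{q-1}\lesssim(N/R)^{2-q}.$$
As $(2-q)/q=(d-1)/(d+3)$, this proves (6.1).

**Step 4: optimality.** We use a waveguide of the kind introduced by Smith and Sogge [SS]. Write $x=(x_1,x')$, and put
$$h=N^{-2/(3+s)},\qquad\varphi(x')=e^{-\langle x'\rangle},\qquad W=\varphi^{-1}\sum_{i\ge2}\partial_i^2\varphi.$$
The function $W$ is bounded, as are all its derivatives. So for large $N$ the metrics
$$g_k=\nu_k\operatorname{diag}\big(1+h^{1+s}W(x'/h),1,\dots,1\big)$$
satisfy the hypotheses with uniform constants.

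Choose $b\in\mathcal S(\mathbb R)$ with $\hat b$ compactly supported and $|b|\ge1$ on $[-3,3]$. Set
$$u_k=e^{iN\theta_k}b(\theta_k)\varphi(x'/h),\qquad\theta_k=x_1-\sqrt{\nu_k}\,t.$$
Since $N^2h^{1+s}=h^{-2}$, the leading terms of the equation cancel. Thus
$$\|\nabla_{t,x}u_k(0)\|_2+\|f_k\|_{L^1L^2}\lesssim Nh^{(d-1)/2},\qquad\|u_1u_2\|_q\gtrsim h^{(d-1)/q}.$$
Because $Nh\ge N^{1/3}$, a smooth cutoff to $|\xi'|\le\epsilon_*N/4$ causes only errors that decay rapidly in $N$. The constant in Theorem 3 is therefore at least a multiple of
$$h^{-(d-1)(1-1/q)}=N^{\frac4{3+s}\frac{d-1}{d+3}}.\qquad∎$$

## 7. Proof of Corollary 4

By a partition of unity, assume that each $b_j$ is supported in a small neighbourhood of a point $(z_0,\omega_j)$. Rotate the $z$ coordinates so that the time direction lies in neither $\Pi_1$ nor $\Pi_2$. Then $\partial_x\partial_\omega\phi_j$ is invertible. So there are real $P_j\in C_c^\infty$ such that, near $\operatorname{supp}b_j$,
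$$\partial_t\phi_j+P_j(z,\partial_x\phi_j)=0.$$
The symbols $p_j(z,\xi)=P_j(z/R,\xi)$ are admissible at scale $R$. The space $\Pi_1\cap\Pi_2$ projects isomorphically onto $\Delta^\perp$. The hypothesis therefore says that $\mathcal D_1\mathcal D_2\neq0$.

Let $\Omega$ be the $R$-dilate of a small ball about $z_0$ containing the $z$-supports of the $b_j$. If the supports are small enough, we can choose cutoffs $\chi_j(\xi)$ equal to one near $\partial_x\phi_j(\operatorname{supp}b_j)$, such that $|\mathcal D_j|\gtrsim1$ on $\Omega\times\operatorname{supp}\chi_1\times\operatorname{supp}\chi_2$.

Put $u_j=T_j^Rf_j$. Hörmander's $L^2$ theorem [H] states that $\sup_t\|T_j^Rf(t)\|_2\lesssim\|f\|_2$ when $\det\partial_x\partial_\omega\phi_j\ne0$ on the support of the amplitude. The bound is uniform over bounded sets of amplitudes in $C_c^\infty$.

By stationary phase, $(D_t+p_j(z,D))T_j^R$ is, up to a rapidly decaying error, an operator with the same phase and with amplitude
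$$\big(\partial_t\phi_j+P_j(z,\partial_x\phi_j)\big)b_j+O_{C_c^\infty}(1/R)=O_{C_c^\infty}(1/R).$$
With (2.1), this gives $\|\chi_j(D)u_j\|_{X_{p_j}}\lesssim\|f_j\|_2$. Nonstationary phase gives $|u_j-\chi_j(D)u_j|\lesssim R^{-10d}\|f_j\|_2$. Theorem 1(ii) now proves the corollary. ∎
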